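\documentclass{article}

\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newcommand*{\be}{\begin{equation}}
\newcommand*{\ee}{\end{equation}}
\newcommand*{\Zb}{\mathbb Z}
\newcommand*{\Rb}{\mathbb R}
\newcommand*{\om}{\omega}
\newcommand*{\vr}{\varrho}
\newcommand*{\vp}{\varphi}
\newcommand*{\ve}{\varepsilon}
\newcommand*{\de}{\delta}
\newcommand*{\la}{\lambda}
\newcommand*{\te}{\theta}
\newcommand*{\Pv}{{\bf P}}
\newcommand*{\Ev}{{\bf E}}
\newcommand*{\Vv}{{\text{\bf Var}}}
\newcommand*{\Cov}{{\text{\bf Cov}}}
\newcommand*{\Hc}{\mathcal H}
\newcommand*{\Lc}{\mathcal L}
\newcommand*{\Nc}{\mathcal N}
\newcommand*{\Jc}{\mathcal J}
\newcommand*{\wt}{\widetilde}
\newcommand*{\wih}{\widehat}
\newcommand*{\ind}{\mathbf 1}
\newcommand*{\fl}[1]{\lfloor{#1}\rfloor}
\newcommand*{\di}{\,\text{\rm d}}

\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
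\newtheorem{cor}[tm]{Corollary}
\newtheorem{lm}[tm]{Lemma}

\numberwithin{equation}{section}

\begin{document}
\title{Fluctuation bounds in the $K$-exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove $t^{1/3}$-order current fluctuations in a family of particle systems whose stationary distributions are not known. The family contains the \emph{totally asymmetric $K$-exclusion process} and the one dimensional restricted solid-on-solid model. At almost every density the variance of the current across the characteristic is $O(t^{2/3})$, and the second class particle fluctuates by $O(t^{2/3})$. Both orders are exact at every noninteger density where the hydrodynamic flux has a nonzero second derivative. With no hypothesis on the flux, the variance has exact order $t^{2/3}$ in the $L^{3/2}$ norm over any interval of densities. We also prove that the flux is strictly concave. The main tool is a coupling that inserts or deletes a lattice site along a competition interface.
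\end{abstract}

\section{Introduction}

In a one dimensional driven system with one conserved quantity, the current across a characteristic is expected to fluctuate on the scale $t^{1/3}$ whenever the hydrodynamic flux has nonzero curvature. Bal\'azs, Komj\'athy and Sepp\"al\"ainen \cite{unipq3} derived this scaling from a coupling property that they call microscopic concavity or convexity. In \cite{bricks} they verified the property for the exponential bricklayers process. Their method uses explicit product stationary distributions, as does the earlier work \cite{asep} on simple exclusion. So do the results of Quastel and Valk\'o \cite{qv} and of Landon, Noack and Sosoe \cite{lns} on nonintegrable models. But a typical choice of jump rates has no product stationary distribution. The introduction of \cite{bricks} voices the expectation that the scaling survives for many such models.

We prove this for the standard example, the totally asymmetric $K$-exclusion process. Here a site holds at most $K$ particles, and at rate one it passes a particle to its right neighbor if there is room. For $K=2$ the height function is the restricted solid-on-solid model of Kim and Kosterlitz \cite{kk}. We also allow particles to move in batches, with arbitrary rates for the batch sizes. For $K\ge2$ no formula is known for the stationary distributions or for the flux of $K$-exclusion. Sepp\"al\"ainen \cite{kexcl} proved the hydrodynamic limit and the concavity of the flux; see also \cite{bgrs}. For the restricted solid-on-solid model Sudijono \cite{sud} bounded the variance of the height above by $Ct$ and below by $c\log t$. We know of no earlier upper bound $t^{1-\ve}$ for these processes when $K\ge2$, nor of a proof that the flux is strictly concave.

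Product measures serve in \cite{unipq3} to provide three facts:
\begin{enumerate}
\item the number of particles on $n$ consecutive sites fluctuates by at most $\sqrt n$,\label{it:up}
\item it fluctuates by at least $\sqrt n$,\label{it:low}
\item the variance of the current is at most a constant times the mean deviation of a second class particle.\label{it:var}
\end{enumerate}
The third is a consequence of an exact identity \cite{varj2nd}. We obtain versions of all three directly from the dynamics, uniformly in time.

Here is the idea. By time reversal, the heights at two sites can be read from two growing wedges. The lower envelope of the wedges is itself a $K$-exclusion process, and a competition interface separates the part that comes from the left wedge from the part that comes from the right one. We cut the lattice along this interface and insert one column, or delete one. As the interface is adapted, the modified system of Poisson clocks has the original law. It drives two wedges whose distance has changed by one. The resulting change in the joint law of the two heights has a sign, up to an error which is bounded and which vanishes unless two optimal paths nearly meet. Summing over the distance gives properties \ref{it:up}--\ref{it:var}. A comparison of nearby densities then bounds the wandering of optimal paths by the fluctuations of the height. Together with property \ref{it:var} this determines the exponents.

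Several ingredients are borrowed. The variational description of the process is due to Sepp\"al\"ainen \cite{kexcl}, and its path form with time reversal appears in \cite{sud}. For $K=1$ the insertion of a column corresponds to the representation of a second class particle by a hole-particle pair, used by Ferrari and Pimentel \cite{fp}. The control of exit points by a change of density goes back to Cator and Groeneboom \cite{cg}, and our lower bound uses a local comparison in the manner of Cator and Pimentel \cite{cp}. It is well understood that diffusive increments and curvature should together yield the exponent $1/3$; see \cite{np,chat,ak}. What is new here is the proof of properties \ref{it:up}--\ref{it:var} without knowledge of the equilibria, and a way of using them that loses no logarithms and needs no regularity of the flux.

Let us also say what is not proved. A concave flux has a second derivative almost everywhere, but we do not show that this derivative exists and is nonzero at any prescribed density. The two-sided bound at a fixed density therefore keeps the curvature hypothesis of \cite{unipq3}. The upper bound at almost every density and the two-sided bound averaged over densities are unconditional. The lower bound at a fixed density excludes integer densities. We obtain no limit distribution, and we do not treat attractive systems that lack the variational description.

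Section \ref{sc:model} introduces the model and states the results, together with the precise form of properties \ref{it:up}--\ref{it:var}. These properties are proved in Section \ref{sc:cmp}. Section \ref{sc:up} contains the upper bounds, and Section \ref{sc:low} the lower bounds. Strict concavity and the averaged bound are proved in Section \ref{sc:avg}. An elementary maximal inequality is left to the Appendix.

\section{The model, properties and results}\label{sc:model}

\subsection{The model}

Fix an integer $K\ge1$ and rates $\la_1,\dots,\la_K\ge0$ with $\la:=\sum_n\la_n>0$. Site $i\in\Zb$ holds $\om_i\in\{0,\dots,K\}$ particles. For each $i$ and $n$, at rate $\la_n$,
\[
\min\{n,\ \om_i,\ K-\om_{i+1}\}\quad\text{particles jump from $i$ to $i+1$.}
\]
The $K$-exclusion process is the case $\la_1=1$, $\la_2=\dots=\la_K=0$. Define column heights by $\om_i=h_{i-1}-h_i$. The move then reads
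\be
h_i\longrightarrow\min\{h_i+n,\ h_{i-1},\ h_{i+1}+K\}.\label{eq:move}
\ee
Unless stated otherwise we normalize by $h_0(0)=0$. Then $h_i(t)$ is the net number of particles that cross the line from $(1/2,\,0)$ to $(i+1/2,\,t)$ from left to right.

Rule \eqref{eq:move} also makes sense for real heights. We call $h\in\Rb^\Zb$ a \emph{profile} if $0\le h_{i-1}-h_i\le K$ for all $i$, and we allow the process to start from any profile. The \emph{flat} profile of density $\vr$ is $h_i=-\vr i$.

\subsection{The basic coupling}

Attach to each column $i$ an independent Poisson clock whose rings carry the mark $n$ at rate $\la_n$. At a ring apply \eqref{eq:move}. In the basic coupling all processes use the same clocks. The height $h_i(t)$ depends only on the clocks and initial heights in an interval around $i$, whose extent on either side is dominated by a Poisson($\la t$) variable. We refer to this as finite speed of propagation.

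The map \eqref{eq:move} is monotone in the heights and commutes with infima and with the addition of constants. It also preserves the sitewise order of the increments, since it replaces $(\om_i,\om_{i+1})$ by
\[
\bigl(\max\{\om_i-n,\ 0,\ \om_i+\om_{i+1}-K\},\ \ \min\{\om_{i+1}+n,\ \om_i+\om_{i+1},\ K\}\bigr).
\]

Let $\Lc_t(x,y)$ be the height at column $y$ and time $t$ of the process started from the \emph{wedge} $y\mapsto K(x-y)^+$. Every profile satisfies $h_y=\min_x\{h_x+K(x-y)^+\}$. Hence, as in \cite{kexcl},
\be
h_y(t)=\min_{x\in\Zb}\{h_x(0)+\Lc_t(x,y)\}.\label{eq:var}
\ee
The minimum is attained, by finite speed of propagation. We call a minimizer an \emph{exit point} for column $y$. The increments of the wedges are ordered, and therefore
\be
\Lc_t(x,y)-\Lc_t(x,y')\quad\text{is nondecreasing in $x$ whenever }y<y'.\label{eq:monge}
\ee

On profiles, \eqref{eq:move} amounts to adding $n$ to $h_i$ and then applying the map $h\mapsto\min_x\{h_x+K(x-\cdot\,)^+\}$. So $\Lc_t(x,y)$ is the least cost of a path on the columns from $x$ at time $0$ to $y$ at time $t$. A step to the left costs $K$, a step to the right is free, and a ring on the occupied column costs its mark. Reflecting both space and time gives
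\be
\bigl(\Lc_t(x,y)\bigr)_{x,y}\overset{\text d}=\bigl(\Lc_t(-y,-x)\bigr)_{x,y}.\label{eq:rev}
\ee

Given an integer configuration, add a particle at the rightmost site $i\le0$ that is not full, and run both systems in the basic coupling. They always differ by a single \emph{second class particle}, whose position we denote by $Q(t)$. The new initial profile is the largest one below $h_x(0)+\ind\{x<0\}$. So by \eqref{eq:var}, $Q(t)>y$ exactly when all exit points for column $y$ are negative. If the initial increments are translation invariant, then
\be
Q(t)\overset{\text d}=-Z(t),\qquad Z(t):=\text{the largest exit point for column }0.\label{eq:qz}
\ee

\subsection{Hydrodynamics}

For $\vr\in[0,K]$ the height at the origin from the flat profile is
\[
f_t(\vr):=\min_x\{\Lc_t(x,0)-\vr x\}.
\]
Put $e_t(\vr)=\Ev f_t(\vr)$. The mean profile at time $s$ is $e_s(\vr)-\vr x$, and \eqref{eq:var} is concave in the initial profile. Jensen's inequality gives $e_{s+t}\le e_s+e_t$. The \emph{hydrodynamic flux} is
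\be
\Hc(\vr):=\lim_{t\to\infty}\frac{e_t(\vr)}t=\inf_{t>0}\frac{e_t(\vr)}t.\label{eq:flux}
\ee
It is concave, and $0\le\Hc(\vr)\le\la\min\{\vr,K-\vr\}$. We write $\Hc'$ for the right derivative and $V^\vr=\Hc'(\vr)$ for the characteristic speed. The curvature of the flux is the measure
\[
\mu:=-\di\Hc'\quad\text{on }(0,K),
\]
whose total mass is at most $2\la$. We say that $\Hc''(\vr)$ exists if $\Hc'$ is differentiable at $\vr$. This holds for Lebesgue almost every $\vr$.

With $B_\ve(\vr)=(\vr-\ve,\,\vr+\ve)\subset(0,K)$, concavity gives
\be
0\le\Hc(\vr)\pm\ve V^\vr-\Hc(\vr\pm\ve)\le2\Hc(\vr)-\Hc(\vr+\ve)-\Hc(\vr-\ve)\le\ve\mu(B_\ve(\vr)).\label{eq:second}
\ee

\subsection{Results}

The first theorem supplies the stationary processes. Here $\{\vr\}$ is the fractional part of $\vr$.

\begin{tm}\label{tm:eq}
There is a weakly continuous family $\nu^\vr$, $0<\vr<K$, of translation invariant stationary distributions on $\{0,\dots,K\}^\Zb$ with the following properties. Under $\nu^\vr$ the density is $\vr$, the mean current is $\Hc(\vr)>0$, and for all $n\ge1$
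\[
\{\vr\}(1-\{\vr\})\,n\le\Vv(\om_1+\dots+\om_n)\le80K^2n.
\]
\end{tm}

We write $\Pv^\vr$, $\Ev^\vr$ and $\Vv^\vr$ for the process started from $\nu^\vr$.

\begin{tm}\label{tm:main}
Let $\vr\in(0,K)$ be any density at which $\Hc''(\vr)$ exists. There is a constant $C$ such that for all $t\ge1$ and $1\le m<3$,
\[
\Vv^\vr\bigl(h_{\fl{V^\vr t}}(t)\bigr)\le Ct^{2/3}\qquad\text{and}\qquad\Ev^\vr|Q(t)-V^\vr t|^m\le\frac C{3-m}\,t^{2m/3}.
\]
If also $\Hc''(\vr)\ne0$ and $\vr\notin\Zb$, then there is $c>0$ such that for all large $t$ and $1\le m<3$,
\[
\Vv^\vr\bigl(h_{\fl{V^\vr t}}(t)\bigr)\ge ct^{2/3}\qquad\text{and}\qquad\Ev^\vr|Q(t)-V^\vr t|^m\ge c\,t^{2m/3}.
\]
\end{tm}

Scaling theory predicts that the power $3/2$ of the variance is proportional to $|\Hc''(\vr)|\,t$. This suggests integrating that power over the density, and the result needs no hypothesis on the flux.

\begin{tm}\label{tm:avg}
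For every compact interval $I\subset(0,K)$ of positive length there are $0<c<C<\infty$ such that for all large $t$,
\[
ct\le\int_I\Bigl[\Vv^\vr\bigl(h_{\fl{V^\vr t}}(t)\bigr)\Bigr]^{3/2}\di\vr\le Ct.
\]
\end{tm}

\begin{tm}\label{tm:strict}
The flux $\Hc$ is strictly concave. For each $\vr\in(0,K)$ there is $c>0$ such that $\mu(B_\ve(\vr))\ge c\ve^2$ for all small $\ve$.
\end{tm}

The proofs also cover some nonstationary processes.

\begin{cor}[Other initial states]\label{cr:iid}
The variance bounds of Theorem \ref{tm:main} hold, under the same hypotheses, for i.i.d.\ initial increments with mean $\vr$ and for the initial heights $\fl{-\vr i}$. If $\Hc''(\vr)$ exists, then in both cases $|\Ev h_0(t)-t\Hc(\vr)|\le Ct^{1/3}$ for $t\ge1$.
\end{cor}

\begin{cor}[Transport of the initial fluctuations]\label{cr:tr}
If $\Hc''(\vr)$ exists, then for $t\ge1$,
\[
\sup_{i\in\Zb}\Ev^\vr\bigl[h_i(t)-h_{i-\fl{V^\vr t}}(0)-t(\Hc(\vr)-\vr V^\vr)\bigr]^2\le Ct^{2/3}.
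\]
\end{cor}

\subsection{Comparison inequalities}

We now formulate properties \ref{it:up}--\ref{it:var}. For the flat profile with $0<\vr<K$, define the set of near minimizers and its radius by
\[
\Nc=\{x:\ \Lc_t(x,0)-\vr x\le f_t(\vr)+2K\},\qquad R=\max_{x\in\Nc}|x+V^\vr t|.
\]
The \emph{two-point law} of density $\vr$ is the law on $\{\fl\vr,\,\fl\vr+1\}$ with mean $\vr$.

\begin{pr}\label{pr:cmp}
Let the initial increments be i.i.d., with values in $[0,K]$ and mean $\vr\in(0,K)$. Fix $t\ge0$ and put $X_r=\om_1(t)+\dots+\om_r(t)$.
\begin{itemize}
\item[{\rm(a)}] For all $\te\in\Rb$ and $r\ge0$,
\be
\Ev\,e^{\te(X_r-\vr r)}\le e^{40K^2\te^2r}.\label{eq:subg}
\ee
\item[{\rm(b)}] If the initial increments have the two-point law, then $\Ev\Psi(X_r)\ge\Ev\Psi(\om_1(0)+\dots+\om_r(0))$ for every convex $\Psi$.
\item[{\rm(c)}] For the flat profile and all $r\ge0$,
\[
\Cov(h_0(t),h_r(t))\le8K^2\,\Ev(2R-r)^+.
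\]
In particular, $\Vv f_t(\vr)\le16K^2\,\Ev R$.
\end{itemize}
\end{pr}

\section{Proof of the comparison inequalities}\label{sc:cmp}

\subsection{Cutting along the interface}

Fix an integer $r\ge1$ and a real $d\in(0,Kr)\setminus\Zb$. Consider the two coupled processes
\[
h^1_y(t)=\Lc_t(0,y)+d,\qquad h^2_y(t)=\Lc_t(r,y).
\]
By \eqref{eq:monge} the difference $h^1_y-h^2_y$ is nondecreasing in $y$. It is never zero. It equals $d-Kr$ far to the left and $d$ far to the right. Hence there is an \emph{interface} $k=k(t)\in\Zb$ with
\[
h^1_y<h^2_y\quad\text{for }y\le k,\qquad h^1_y>h^2_y\quad\text{for }y>k.
\]
A ring changes only one column. So the interface can move only at a ring of column $k$ or $k+1$.

Consider a ring with mark $n$ at column $k+1$. Of the three candidates in \eqref{eq:move}, $h_k$ is smaller for $h^1$, while $h_{k+1}+n$ and $h_{k+2}+K$ are smaller for $h^2$. The smallest of all six candidates decides which process is lower afterwards. The same reasoning applies at column $k$. With primes for the values after the ring, the possibilities are as follows.
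\begin{itemize}
\item[(R)] A ring at $k+1$ either moves the interface to $k+1$, and then $(h^1_{k+1})'=h^1_k$; or leaves it in place, and then $(h^2_{k+1})'=\min\{h^2_{k+1}+n,\ h^2_{k+2}+K\}$.
\item[(L)] A ring at $k$ either moves the interface to $k-1$, and then $(h^2_k)'=h^2_{k+1}+K$; or leaves it in place, and then $(h^1_k)'=\min\{h^1_k+n,\ h^1_{k-1}\}$.
\end{itemize}

In the next two lemmas we drive a third process $\wt h$ by reassigning the clocks according to the current value of $k$. At every moment each column of $\wt h$ has exactly one clock, and different columns have different clocks. So $\wt h$ has the correct jump rates. All three processes are full far to the left and empty far to the right. Only finitely many rings have an effect in a bounded time interval, and we may argue by induction over them.

\begin{lm}[Insertion]\label{lm:ins}
For any $b\in\Rb$ there is a coupling of $(h^1,h^2)$ with a process $\wt h$ that has the law of $\min\{\Lc_t(-1,\cdot)+d+b,\ \Lc_t(r,\cdot)\}$, such that at all times
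\be
\wt h_{y-1}\le h^1_y+b\quad\text{for }y\le k,\qquad\wt h_y\le h^2_y\quad\text{for }y>k.\label{eq:ins}
\ee
\end{lm}

\begin{proof}
Start from $\wt h_y=\min\{h^1_{y+1}+b,\ h^2_y\}$, which satisfies \eqref{eq:ins}. For $y\le k$ let clock $y$ drive column $y-1$ of $\wt h$. For $y>k$ let clock $y$ drive column $y$. Column $k$ of $\wt h$ uses an extra independent clock. The law of $\wt h$ is as claimed because the dynamics commutes with minima.

The extra clock changes a height that does not occur in \eqref{eq:ins}. A ring at $y\le k-1$ or $y\ge k+2$ preserves \eqref{eq:ins} by the monotonicity of \eqref{eq:move}, since the required inequality holds for all three heights involved.

After a ring at $k$ we have $\wt h'_{k-1}\le\min\{h^1_k+n,\ h^1_{k-1}\}+b$. By (L) this is enough if the interface stays. If it moves, the inequality for $\wt h_{k-1}$ is no longer required, and the only new requirement is $\wt h_k\le(h^2_k)'$. This holds because
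\be
\wt h_k\le\wt h_{k+1}+K\le h^2_{k+1}+K=(h^2_k)'.\label{eq:leftmove}
\ee
After a ring at $k+1$ we have $\wt h'_{k+1}\le\min\{h^2_{k+1}+n,\ h^2_{k+2}+K\}$. By (R) this is enough if the interface stays. If it moves, the inequality for $\wt h_{k+1}$ is dropped, and the new requirement follows from $\wt h_k\le\wt h_{k-1}\le h^1_k+b=(h^1_{k+1})'+b$.
\end{proof}

When a column is deleted, the two sides of the interface must share a column. The extra height $K$ in the next lemma makes room for this.

\begin{lm}[Deletion]\label{lm:del}
There is a coupling of $(h^1,h^2)$ with a process $\wt h$ that has the law of $\min\{\Lc_t(1,\cdot)+d+K,\ \Lc_t(r,\cdot)\}$, such that at all times
\be
\wt h_{y+1}\le h^1_y+K\quad\text{for }y\le k,\qquad\wt h_y\le h^2_y\quad\text{for }y>k.\label{eq:del}
\ee
\end{lm}

\begin{proof}
Start from $\wt h_y=\min\{h^1_{y-1}+K,\ h^2_y\}$. For $y<k$ let clock $y$ drive column $y+1$ of $\wt h$. For $y>k$ let clock $y$ drive column $y$. Clock $k$ is ignored by $\wt h$.

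Rings at $y\le k-1$ or $y\ge k+2$ preserve \eqref{eq:del} by monotonicity. A ring at $k$ leaves $\wt h$ unchanged and can only raise $h^1$ and $h^2$. If it moves the interface, the new requirement is \eqref{eq:leftmove} again.

After a ring at $k+1$ we have $\wt h'_{k+1}\le\min\{h^2_{k+1}+n,\ h^2_{k+2}+K\}$. In particular,
\[
\wt h'_{k+1}\le h^2_{k+1}+K<h^1_{k+1}+K\le h^1_k+K.
\]
So the first inequality of \eqref{eq:del} survives at $y=k$. If the interface stays, the second one survives at $y=k+1$, by (R). If it moves, the new requirement follows from $\wt h_{k+2}\le\wt h'_{k+1}\le h^1_k+K=(h^1_{k+1})'+K$.
\end{proof}

\subsection{From wedges to heights}

Let $\vp_y=h_{-y}(0)$. Thus $\vp$ is independent of the clocks, $\Ev\vp_y=\vr y$, and the increments $\vp_{y+1}-\vp_y\in[0,K]$ are i.i.d. Define
\[
F_x=\min_y\{\Lc_t(x,y)+\vp_y\}.
\]
By \eqref{eq:var} and \eqref{eq:rev}, $(F_x)_x$ has the law of $(h_{-x}(t))_x$. In particular $\Ev F_x=\Ev F_0+\vr x$, and $F_{x+r}-F_x$ has the law of $X_r$. For the rest of this section put $X=F_r-F_0\in[0,Kr]$, and
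\[
F_0^-=\min_{y\le k}\{\Lc_t(0,y)+\vp_y\},\qquad F_r^+=\min_{y>k}\{\Lc_t(r,y)+\vp_y\},
\]
where $k=k(t)$. Given the clocks, $k$ is a constant. We will also use the following remark. If a functional of $\vp$ commutes with the addition of constants, then its expectation depends only on $\Ev\vp_0$ and the law of the increments.

\begin{proof}[Proof of Proposition \ref{pr:cmp}{\rm(b)}]
Put $j=\fl\vr$. Take an integer $m\in[j+1,\,Kr+j]$, and apply Lemma \ref{lm:ins} with $d=m-j-\frac12$ and $b=j+\frac12$. Adding $\vp$ and minimizing gives
\[
\Ev\min\{F_{-1}+m,\ F_r\}\le\Ev\min\Bigl\{\min_{y\le k}[\Lc_t(0,y)+m+\vp_{y-1}],\ \min_{y>k}[\Lc_t(r,y)+\vp_y]\Bigr\}.
\]
Let $\xi=\vp_k-\vp_{k-1}$. Define $\wih\vp_y=\vp_{y-1}+\xi$ for $y\le k$, and $\wih\vp_y=\vp_y$ for $y>k$. Given the clocks, $\wih\vp_y$ has mean $\vr y$, and the increments of $\wih\vp$ are i.i.d.\ and independent of $\xi$. Writing the right side in terms of $\wih\vp$, we find that it equals
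\[
\Ev\min\{F_0^-+m-\xi,\ F_r^+\},
\]
where now $\xi$ has the two-point law and is independent of everything else.

The number $m-\xi$ is $d-\frac12$ or $d+\frac12$, and $\Lc_t$ is integer valued. Therefore $\Lc_t(0,y)+m-\xi\le\Lc_t(r,y)$ for $y\le k$, and the reverse inequality holds for $y>k$. So the last minimum is unchanged if $F_0^-$ and $F_r^+$ are replaced by $F_0$ and $F_r$. Subtracting $\Ev F_{-1}=\Ev(F_0-\xi)$ gives
\be
\Ev\min\{m,\ X_{r+1}\}\le\Ev\min\{m,\ X_r+\xi\}.\label{eq:cx}
\ee
For the remaining integers $m$, and for all integers when $r=0$, the right side is $\min\{m,\ \vr(r+1)\}$. Then \eqref{eq:cx} is Jensen's inequality. Both sides are linear between consecutive integers, so \eqref{eq:cx} holds for all real $m$.

The two variables have equal means. Hence $X_{r+1}$ dominates $X_r+\xi$ in the convex order. This order is preserved by adding an independent variable, and the claim follows by induction on $r$.
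\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:cmp}{\rm(a)} and {\rm(c)}]
Lemma \ref{lm:del} gives
\begin{multline*}
\Ev\min\{F_1+d+K,\ F_r\}\\
\le\Ev\min\Bigl\{\min_{y\le k}[\Lc_t(0,y)+d+K+\vp_{y+1}],\ \min_{y>k}[\Lc_t(r,y)+\vp_y]\Bigr\}.
\end{multline*}
This time let $\wih\vp_y=\vp_{y+1}-\xi'$ for $y\le k$ and $\wih\vp_y=\vp_y$ for $y>k$, with $\xi'$ an independent copy of an increment. Again $\wih\vp$ has the same mean and the same law of increments as $\vp$, and $\wih\vp_{k+1}-\wih\vp_k=\xi'$. Hence
\be
\Ev\min\{F_1+d+K,\ F_r\}\le\Ev U,\qquad U:=\min\{F_0^-+d+K+\xi,\ F_r^+\},\label{eq:U}
\ee
where $\xi=\vp_{k+1}-\vp_k$. For $d<0$ put $k=\infty$, and for $d>Kr$ put $k=-\infty$. In both cases put $\xi=\vr$ and read an empty minimum as $+\infty$. Then \eqref{eq:U} holds trivially for these $d$ too. We discard the countably many $d$ that are integers or atoms of $X$.

Compare $U$ with $T:=\min\{F_0+d+K+\vr,\ F_r\}$. The definition of the interface gives $\min\{F_0+d,\ F_r\}=\min\{F_0^-+d,\ F_r^+\}$. If $X<d$, it follows that $F_r^+=F_r$, so $U\le F_r=T$. If $X>d$, it follows that $F_0^-=F_0$, so $U\le F_0+d+K+\xi$. In that case $T\ge F_0+d$, and $T=F_0+d+K+\vr$ as soon as $X\ge d+2K$. Thus
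\be
U-T\le(\xi-\vr)\ind\{X>d\}+2K\,\ind\{d<X<d+2K\}.\label{eq:UT}
\ee
Replacing the increment $\xi$ by zero changes $X$ by at most $K$ and makes it independent of $\xi$. So the first term on the right has expectation at most $K\,\Pv\{|X-d|\le K\}$.

Put $a=d+K+\vr$. Since $\Ev F_1=\Ev F_0+\vr$, inequality \eqref{eq:U} can be rewritten as
\be
\Ev(X_r-a)^+-\Ev(X_{r-1}+\vr-a)^+\le\Ev(U-T).\label{eq:stop}
\ee
By the above, the right side is at most $3K\,\Pv\{|X-d|\le2K\}$. Let $\Psi$ be smooth and convex. Multiply \eqref{eq:stop} by $\Psi''(a-\vr r)$ and integrate over $a$ to get
\[
\Ev\Psi(X_r-\vr r)-\Ev\Psi(X_{r-1}-\vr(r-1))\le12K^2\,\Ev\max_{|w|\le4K}\Psi''(X_r-\vr r+w).
\]
Write $m_r$ for the left side of \eqref{eq:subg}. For $|\te|\le1/(8K)$ the choice $\Psi(x)=e^{\te x}$ gives $m_r-m_{r-1}\le20K^2\te^2m_r$, and so $m_r\le e^{40K^2\te^2}m_{r-1}$. For larger $|\te|$ use $|X_r-\vr r|\le Kr$. This proves (a).

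For (c) we have $\vp_y=\vr y$ and $\xi=\vr$. Let
\[
\Nc_x=\{y:\ \Lc_t(x,y)+\vp_y\le F_x+2K\}.
\]
By \eqref{eq:rev}, $\Nc_x$ has the law of $x-\Nc$. Suppose $U>T$. Then $d<X<d+2K$ by \eqref{eq:UT}, so $F_0^-=F_0$, and therefore $F_r^+>F_r$. So $F_r$ is attained at some $y\le k$. For this $y$,
\[
\Lc_t(0,y)+\vp_y<\Lc_t(r,y)+\vp_y-d=F_r-d<F_0+2K.
\]
Hence $y\in\Nc_0\cap\Nc_r$, and we have shown that
\[
U-T\le2K\,\ind\{d<X<d+2K,\ \Nc_0\cap\Nc_r\ne\emptyset\}.
\]
If the two sets meet, one of them has radius at least $r/2$ around its center. Integrating \eqref{eq:stop} against $\Psi''=2$ now gives
\[
\Vv X_r-\Vv X_{r-1}\le8K^2\,\Pv\{\Nc_0\cap\Nc_r\ne\emptyset\}\le16K^2\,\Pv\{2R\ge r\}.
\]
The left side equals $2\Cov(h_0(t),h_{r-1}(t))-2\Cov(h_0(t),h_r(t))$. These covariances tend to zero as $r\to\infty$, by finite speed of propagation. Summation over $r$ proves (c).
\end{proof}

\section{Upper bounds}\label{sc:up}

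\subsection{The stationary distributions}

Start the process from i.i.d.\ increments with the two-point law of density $\vr$, and average its distribution over the time interval $[0,T]$. The two-point laws increase with $\vr$. In the basic coupling the processes of densities $\vr$ and $\vr'$ therefore differ at a given site with probability at most $|\vr-\vr'|$. So the averages converge, along one sequence $T\to\infty$ for all $\vr$, to a weakly continuous family $\nu^\vr$. The process is Feller, so these measures are stationary. They are translation invariant and inherit the inequalities (a) and (b) of Proposition \ref{pr:cmp}. This proves Theorem \ref{tm:eq} apart from the statement about the mean current, which is settled below.

We call an initial state \emph{standard} of density $\vr$ if its increments are either i.i.d.\ in $[0,K]$ with mean $\vr$, or distributed by $\nu^\vr$. The flat profile is standard. From a standard initial state, \eqref{eq:subg} holds at all times. For a profile $g$, a column $z$ and $\de>0$, put
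\[
M(g,z,\de)=\sup_y\bigl\{|g_y-g_z+\vr(y-z)|-\de|y-z|\bigr\}.
\]
By Lemma \ref{lm:max}, if $g$ is a process with standard initial state, observed at a fixed time, then
\be
\|M(g,z,\de)\|_2\le C/\de.\label{eq:M}
\ee
Here and until the end of Section \ref{sc:exit}, $C$ depends only on $K$.

\subsection{The variance of the current}

For $B_\ve(\vr)\subset(0,K)$ define
\be
s=s_t(\vr,\ve):=\bigl[\ve^{-2}+t\mu(B_\ve(\vr))\bigr]^{1/2}.\label{eq:s}
\ee
Note that $s\ge2/K$. Fix $t$, and write
\[
f=f_t,\qquad\sigma(\vr)=\sqrt{\Vv f(\vr)},\qquad\beta(\vr)=e_t(\vr)-t\Hc(\vr).
\]
By \eqref{eq:flux}, $\beta\ge0$.

We will use the following consequence of \eqref{eq:var}. For any initial profile $g$ and any column $z$, insert the bound $g_x\ge g_z-\vr(x-z)-\de|x-z|-M(g,z,\de)$ and treat $x\ge z$ and $x\le z$ separately. The height at the origin at time $t$ is then at least
\be
g_z+\vr z-M(g,z,\de)+\min\{f(\vr+\de)+\de z,\ f(\vr-\de)-\de z\}.\label{eq:tent}
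\ee

\begin{lm}\label{lm:flat}
We have $\beta(\vr)\le Cs$ and $\|R\|_2\le Cs^2$, and $\sigma(\vr')\le Cs$ whenever $|\vr'-\vr|\le\ve/2$.
\end{lm}

\begin{proof}
Let $\de>0$ be such that $[\vr-2\de,\,\vr+2\de]\subset(0,K)$, and let $\bar\sigma$ be the supremum of $\sigma$ over this interval.

\emph{The mean.} In \eqref{eq:tent}, let $g$ be the process from the flat profile at a time $u$, and use the clocks of $(u,\,u+t]$. Choose $z$ so that the means of the two terms in the minimum differ by at most $\de$. Taking expectations and using \eqref{eq:M},
\[
e_{u+t}(\vr)-e_u(\vr)\ge\tfrac12\bigl[e_t(\vr+\de)+e_t(\vr-\de)\bigr]-\sigma(\vr+\de)-\sigma(\vr-\de)-C/\de.
\]
The average of the left side over $u=0,t,2t,\dots$ converges to $t\Hc(\vr)$. With \eqref{eq:second} we obtain
\[
\beta(\vr+\de)+\beta(\vr-\de)\le t\de\mu(B_\de(\vr))+2\sigma(\vr+\de)+2\sigma(\vr-\de)+C/\de.
\]
Apply this with $\vr+\de$ in place of $\vr$. As $\beta\ge0$, it gives
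\be
\beta(\vr)\le t\de\mu(B_{2\de}(\vr))+4\bar\sigma+C/\de.\label{eq:beta}
\ee

\emph{The near minimizers.} If $x\in\Nc$, then $f(\vr\pm\de)\le f(\vr)+2K\mp\de x$. Hence
\[
\pm\de(x+V^\vr t)\le f(\vr)-f(\vr\pm\de)\pm\de V^\vr t+2K.
\]
By \eqref{eq:second} and $\beta(\vr\pm\de)\ge0$, the mean of the right side is at most $t\de\mu(B_\de(\vr))+\beta(\vr)+2K$. Its standard deviation is at most $2\bar\sigma$. Combining this with \eqref{eq:beta} and Proposition \ref{pr:cmp}(c),
\be
\frac{\sigma(\vr)^2}{16K^2}\le\|R\|_2\le C\Bigl[\de^{-2}+t\mu(B_{2\de}(\vr))+\frac{\bar\sigma}\de\Bigr].\label{eq:loop}
\ee

\emph{Iteration.} For $i\ge1$ let $a_i$ be the supremum of $\sigma(\vr')$ over $|\vr'-\vr|\le(1-2^{-i})\ve$. The sequence $(a_i)$ is bounded, since $f(\vr')$ lies between $0$ and $K$ times the number of rings at column $0$. Apply \eqref{eq:loop} at each such $\vr'$ with $\de=2^{-i-2}\ve$:
\[
a_i^2\le C4^is^2+C2^i\ve^{-1}a_{i+1}\le C4^is^2+\tfrac18a_{i+1}^2.
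\]
Iterating gives $a_1\le Cs$. Finally take $\de=1/(4s)\le\ve/4$ in \eqref{eq:beta} and \eqref{eq:loop}. Then $\bar\sigma\le a_1$, and the remaining two bounds follow.
\end{proof}

\begin{pr}\label{pr:up}
For every standard initial state of density $\vr$, all $t>0$ and all $B_\ve(\vr)\subset(0,K)$,
\[
\Ev\bigl[h_{\fl{V^\vr t}}(t)+\vr\fl{V^\vr t}-t\Hc(\vr)\bigr]^2\le C\bigl[\ve^{-2}+t\mu(B_\ve(\vr))\bigr].
\]
\end{pr}

\begin{proof}
Put $z=-\fl{V^\vr t}$. By translation invariance the variable in brackets on the left has the law of
\be
Y:=h_0(t)-h_z(0)-\vr z-t\Hc(\vr).\label{eq:Y}
\ee
Let $x$ be the largest minimizer in $f(\vr)$. It is independent of $h(0)$. By \eqref{eq:var},
\[
Y\le\bigl[f(\vr)-t\Hc(\vr)\bigr]+\bigl[h_x(0)-h_z(0)+\vr(x-z)\bigr].
\]
The first bracket has $L^2$ norm at most $\beta(\vr)+\sigma(\vr)\le Cs$. The second has second moment at most $C\,\Ev|x-z|\le Cs^2$, by \eqref{eq:subg} and Lemma \ref{lm:flat}.

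In the other direction, use \eqref{eq:tent} with $\de=1/(4s)$. By \eqref{eq:second} and $\beta\ge0$,
\[
-Y\le M(h(0),z,\de)+\sum_\pm|f(\vr\pm\de)-e_t(\vr\pm\de)|+t\de\mu(B_\de(\vr))+\de.
\]
Every term on the right has $L^2$ norm at most $Cs$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{tm:eq}]
Under $\nu^\vr$, $\Ev Y$ equals $t$ times the difference between the mean current and $\Hc(\vr)$. With $\ve$ fixed, Proposition \ref{pr:up} gives $\Ev Y=O(\sqrt t)$. So the difference is zero. If the mean current vanished, then almost surely $\om_i>0$ would force $\om_{i+1}=K$. Every site to the right of an occupied site would then be full. This contradicts \eqref{eq:subg}, as $0<\vr<K$.
\end{proof}

\subsection{Localization of exit points}\label{sc:exit}

\begin{lm}\label{lm:exit}
Take a standard initial state of density $\vr$, and $B_\ve(\vr)\subset(0,K)$. Let $W$ be the largest distance of an exit point for column $0$ from the interval
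\[
\bigl[-t\Hc'(\vr-\ve/2),\ -t\Hc'(\vr+\ve/2)\bigr].
\]
Then $\|W\|_2\le Cs/\ve$.
\end{lm}

\begin{proof}
We treat the right endpoint; the left one is symmetric. Put $\de=\ve/4$ and
\[
z^+=\Bigl\lceil t\,\frac{\Hc(\vr)-\Hc(\vr+2\de)}{2\de}\Bigr\rceil\le1-t\Hc'(\vr+\ve/2).
\]
With $z$ as in \eqref{eq:Y}, we have $|z^+-z|\le t\mu(B_\ve(\vr))+2\le Cs^2$. Let $x\ge z^+$ be an exit point, and write $M=M(h(0),z^+,\de)$. Then
\[
h_x(0)\ge h_{z^+}(0)-(\vr+\de)(x-z^+)-M,\qquad\Lc_t(x,0)\ge f(\vr+2\de)+(\vr+2\de)x.
\]
The left sides add up to $h_0(t)$. Using $t\Hc(\vr)-2\de z^+\le t\Hc(\vr+2\de)\le e_t(\vr+2\de)$, we get
\[
\de(x-z^+)\le Y+\bigl[h_z(0)-h_{z^+}(0)+\vr(z-z^+)\bigr]+\bigl[e_t(\vr+2\de)-f(\vr+2\de)\bigr]+M.
\]
The right side does not depend on $x$. Its four terms have $L^2$ norms at most $Cs$, by Proposition \ref{pr:up}, \eqref{eq:subg}, Lemma \ref{lm:flat} and \eqref{eq:M}, respectively.
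\end{proof}

\subsection{A tail bound for the second class particle}

From now on constants may also depend on the rates and on the density, or interval of densities, under consideration.

\begin{proof}[Proof of the upper bounds in Theorem \ref{tm:main}]
Let $\ve_0=\min\{\vr,K-\vr\}$. As $\Hc''(\vr)$ exists and $\mu$ is finite, there is $\kappa$ with $\mu(B_\ve(\vr))\le\kappa\ve$ for all $\ve\le\ve_0$. Proposition \ref{pr:up} with $\ve=\ve_0t^{-1/3}$ gives the variance bound. For the second class particle we show that
\be
\Pv^\vr\{|Q(t)-V^\vr t|>u\}\le C\,\frac{t^2}{u^3}\qquad\text{for }u\ge t^{2/3}.\label{eq:qtail}
\ee

Suppose first that $u\le10\la t$. Take $\ve=\eta u/t$ with $\eta=\min\{1/(2\kappa),\ \ve_0/(10\la)\}$. The interval of Lemma \ref{lm:exit} contains $-V^\vr t$ and has length at most $u/2$. Also $s^2\le Cu$. By \eqref{eq:qz} and Chebyshev's inequality, the probability is at most $Cs^2/(\ve u)^2\le Ct^2/u^3$.

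For $u>10\la t$, note that $|V^\vr|\le\la$ and that $Q$ makes nearest neighbor jumps at rate at most $2\la$. Moreover $Q(0)$ has an exponential tail, by \eqref{eq:subg}. So the probability is at most $Ce^{-cu}$.

This proves \eqref{eq:qtail}, and the moment bounds follow by integration.
\end{proof}

The same choice of $\ve$ in Proposition \ref{pr:up} proves Corollary \ref{cr:tr}, by translation invariance. It also proves the upper bounds in Corollary \ref{cr:iid}. For the initial heights $\fl{-\vr i}$, observe that this process stays within distance one of the process from the flat profile.

\section{Lower bounds}\label{sc:low}

We show that the increments at time $t$ have forgotten the initial state on the appropriate scale. They are close to those of a second process, which shares the clocks but has an independent initial state.

Fix a compact interval $I\subset(0,K)$ that contains no integer. For an interval $J=[a,\,a+\ve]$ put
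\[
J^*=(a-3\ve,\ a+3\ve),\qquad J^\flat=[a-2\ve,\ a-\ve].
\]
Let $h$ have a standard initial state of density $\vr\in J^\flat$. Let $g$ use the same clocks and start, independently of $h(0)$, from i.i.d.\ increments with the two-point law of density $\vr_+=a+2\ve$. For an integer $\ell\ge1$ put
\[
\Delta=h_0(t)-h_\ell(t),\qquad\Delta^+=g_0(t)-g_\ell(t).
\]

\begin{lm}\label{lm:forget}
Given $D\ge1$ and $\eta>0$, there are $A\ge1$ and $\gamma\in(0,1)$ with the following property. Suppose that $\ve^2\le\gamma$, $J^*\subset I$, and
\be
\mu(J^*)\le D\mu(J),\qquad t\ve^2\mu(J)\ge A.\label{eq:good}
\ee
Then $\Ev|\Delta-\Delta^+|\le\eta\sqrt\ell$ for $\ell=\fl{\gamma\ve^{-2}}$.
\end{lm}

\begin{proof}
Let $x$ be an exit point of $h$ for column $\ell$, and $x'$ an exit point of $g$ for column $0$. If $x\le x'$, then \eqref{eq:var} and \eqref{eq:monge} give
\[
\Delta\le\Lc_t(x,0)-\Lc_t(x,\ell)\le\Lc_t(x',0)-\Lc_t(x',\ell)\le\Delta^+.
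\]

Put $m=t\mu(J)$. Apply Lemma \ref{lm:exit} to both processes, with radius $\ve$. We have $\vr+\ve/2<a$ and $\vr_+-\ve/2>a+\ve$. So the interval for $g$ lies to the right of the interval for $h$, at distance at least $m$. For both processes $s^2\le\ve^{-2}+Dm\le2Dm$. Passing from column $0$ to column $\ell$ shifts the law of the exit points by $\ell$, and $\ell\le m/A\le m/3$ if $A\ge3$. Chebyshev's inequality yields
\[
\Pv\{\Delta>\Delta^+\}\le\Pv\{x>x'\}\le\frac{CDm}{\ve^2m^2}\le\frac{CD}A.
\]

Now $\Ev(\Delta^+-\Delta)=(\vr_+-\vr)\ell\le4\ve\ell\le4\sqrt{\gamma\ell}$. By \eqref{eq:subg}, $\|\Delta-\Delta^+\|_2\le C\sqrt\ell$. Hence, by the Cauchy-Schwarz inequality,
\[
\Ev|\Delta-\Delta^+|=\Ev(\Delta^+-\Delta)+2\,\Ev\max\{\Delta-\Delta^+,\,0\}\le\bigl(4\sqrt\gamma+C\sqrt{D/A}\,\bigr)\sqrt\ell.
\]
Take $\gamma$ small and $A$ large.
\end{proof}

Proposition \ref{pr:cmp}(b) and the usual lower bound on the mean absolute deviation of a binomial variable give a constant $c_1=c_1(I)>0$ such that
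\be
\inf_{m\in\Rb}\Ev|\Delta^+-m|\ge\tfrac12\,\Ev|\Delta^+-\vr_+\ell|\ge c_1\sqrt\ell\qquad\text{for all }\ell\ge1.\label{eq:spread}
\ee
The same bound holds for the number of particles on $\ell$ consecutive sites under $\nu^\vr$, $\vr\in I$.

\begin{pr}\label{pr:low}
Given $I$ and $D$, there are $A,\ve_1,c>0$ such that the following holds. If $\ve\le\ve_1$, $J^*\subset I$ and \eqref{eq:good} is satisfied, then
\[
\Vv\bigl(h_i(t)\bigr)\ge c\,\ve^{-2}
\]
for every $i\in\Zb$ and every standard initial state with density in $J^\flat$.
\end{pr}

\begin{proof}
Use Lemma \ref{lm:forget} with $\eta=c_1/2$, and put $\ve_1=\sqrt\gamma$. Since $\Delta^+$ is independent of $h(0)$, \eqref{eq:spread} applies with $m=\Ev[\Delta\,|\,h(0)]$. Thus
\[
\Ev\bigl|\Delta-\Ev[\Delta\,|\,h(0)]\bigr|\ge\tfrac12c_1\sqrt\ell.
\]
By translation invariance, $v:=\Ev\,\Vv(h_i(t)\,|\,h(0))$ does not depend on $i$. The left side above is at most $2\sqrt v$. Finally $\Vv(h_i(t))\ge v$ and $\ell\ge\gamma\ve^{-2}/2$.
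\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{tm:main}]
Let $I$ be a neighborhood of $\vr$ as above. Take $J=[\vr+\ve,\,\vr+2\ve]$ with $\ve=A't^{-1/3}$, so that $\vr\in J^\flat$. As $t\to\infty$,
\[
\mu(J)\sim|\Hc''(\vr)|\,\ve,\qquad\mu(J^*)\sim6|\Hc''(\vr)|\,\ve.
\]
So for $D=7$ and any prescribed $A$, condition \eqref{eq:good} holds for large $t$ once $A'$ is large enough. Proposition \ref{pr:low} gives the lower bound on the variance. It also completes the proof of Corollary \ref{cr:iid}.

We turn to the second class particle in the stationary process. Put $z=-\fl{V^\vr t}$ and $\Delta_0=h_z(0)-h_{z+\ell}(0)$. For every real $m$ we have $\Ev|\Delta_0-m|\ge\max\{c_1\sqrt\ell,\ |\vr\ell-m|\}$. By \eqref{eq:subg} this is at least a constant times $\|\Delta_0-m\|_2$. The Paley-Zygmund inequality gives $c_2,p>0$, independent of $\ell$ and $m$, with
\be
\Pv^\vr\{|\Delta_0-m|\ge c_2\sqrt\ell\}\ge p.\label{eq:pz}
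\ee
Apply Lemma \ref{lm:forget} with $\eta=c_2p/8$, and choose $A'$ accordingly. Then $\ell$ is of order $t^{2/3}$, and
\[
\Pv\{|\Delta-\Delta^+|\ge\tfrac12c_2\sqrt\ell\}\le p/4.
\]

Let $u=\eta'\ell$, with $\eta'>0$ to be chosen. For $i\in\{0,\ell\}$ define
\begin{align*}
G_i&=\min_{|y|\le u}\{\Lc_t(i+z+y,\,i)-\vr y\},\\
O_i&=\max_{|y|\le u}|h_{i+z+y}(0)-h_{i+z}(0)+\vr y|.
\end{align*}
By Lemma \ref{lm:max} we can fix $\eta'$ so small that $\Pv\{O_0+O_\ell\ge\frac12c_2\sqrt\ell\}\le p/4$.

If column $i$ has an exit point within distance $u$ of $i+z$, then $|h_i(t)-h_{i+z}(0)-G_i|\le O_i$. If this happens for both columns, then
\[
|\Delta_0-m|\le|\Delta-\Delta^+|+O_0+O_\ell,\qquad m:=\Delta^+-G_0+G_\ell.
\]
This $m$ is independent of $h(0)$, so \eqref{eq:pz} applies to it. We conclude that $p\le p/2+2\,\Pv^\vr\{|Z(t)-z|>u\}$. By \eqref{eq:qz}, $|Q(t)-\fl{V^\vr t}|$ exceeds $u$ with probability at least $p/4$. As $u$ is of order $t^{2/3}$, the moment bounds follow.
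\end{proof}

\section{Strict concavity and averaging over the density}\label{sc:avg}

\begin{proof}[Proof of Theorem \ref{tm:strict}]
Start from the flat profile of density $\vr$. Summing Proposition \ref{pr:cmp}(c) over $r$ and using Lemma \ref{lm:flat},
\[
\Sigma_t:=\sum_{r\in\Zb}\Cov(h_0(t),h_r(t))\le C\,\Ev(R+R^2)\le C\,s_t(\vr,\ve)^4,
\]
with $C$ independent of $t$ and $\ve$.

A lower bound on $\Sigma_t$ comes from the total number of rings; compare \cite{np}. Let $N_y$ count the rings at column $y$ during $[0,t]$. Multiplying all rates by a constant is the same as multiplying $t$ by it. The differentiation formula for Poisson processes \cite[Chapter 19]{lp} therefore gives
\[
\sum_y\Cov(h_0(t),N_y)=t\,\partial_te_t(\vr).
\]
All series here converge absolutely, by finite speed of propagation. Apply the Cauchy-Schwarz inequality to $\sum_{i=1}^nh_i(t)$ and $\sum_{i=1}^nN_i$, divide by $n^2$, and let $n\to\infty$. This gives $(t\,\partial_te_t(\vr))^2\le\la t\,\Sigma_t$.

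By \eqref{eq:flux} and Theorem \ref{tm:eq}, for each large $T$ there is $t\in[T,2T]$ with $\partial_te_t(\vr)\ge\Hc(\vr)/2>0$. Combining the two bounds on $\Sigma_t$,
\[
\ve^{-2}+2T\mu(B_\ve(\vr))\ge c\sqrt T.
\]
Choose $T$ so that $c\sqrt T=2\ve^{-2}$. This gives $\mu(B_\ve(\vr))\ge c'\ve^2$ for small $\ve$. In particular $\mu$ charges every open interval, which means that $\Hc$ is strictly concave.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:avg}]
Write $v(\vr)=\Vv^\vr(h_{\fl{V^\vr t}}(t))$. A dyadic interval is one of the form $J=[i2^{-n},\,(i+1)2^{-n})$. Call it \emph{$A$-heavy} if $t|J|^2\mu(J)\ge A$. As $\mu$ is finite, heavy intervals have lengths bounded away from zero when $t$ is fixed.

\emph{Upper bound.} Fix a dyadic length $\ve_0$ less than half the distance from $I$ to $\{0,K\}$. We consider only intervals of length at most $\ve_0$, and take $A=1$. Given $\vr\in I$, let $\ve$ be the largest dyadic length such that the dyadic interval of this length containing $\vr$, and its two neighbors, are not heavy. Then $t\mu(B_\ve(\vr))\le3\ve^{-2}$. So $v(\vr)\le C\ve^{-2}$ by Proposition \ref{pr:up}. If $\ve<\ve_0$, then $\vr$ lies in a heavy interval of length $2\ve$ or in a neighbor of one. Therefore
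\[
\int_Iv(\vr)^{3/2}\di\vr\le C+C\sum_{J\text{ heavy}}|J|^{-2}.
\]
Every heavy interval contains a minimal one. The intervals that contain a given minimal heavy $J'$ contribute at most $\frac43|J'|^{-2}\le\frac43t\mu(J')$ to the sum. Minimal heavy intervals are disjoint, so the sum is at most $3\la t$.

\emph{Lower bound.} By shrinking $I$ we may assume that it contains no integer. Take $D=6\cdot8^3$, and let $A$ and $\ve_1$ be given by Proposition \ref{pr:low}. Put $w(J)=\operatorname{dist}(J,\Rb\setminus I)$. Let $\Jc$ be the finite family of $A$-heavy intervals with $|J|\le\ve_1$ and $w(J)\ge6|J|$, and put
\[
S=\sum_{J\in\Jc}w(J)\,|J|^{-2}.
\]

We claim that $S\ge ct$ for large $t$. Fix a dyadic $J_0$ with $|J_0|\le\ve_1$ and $w(J_0)\ge6|J_0|$. By Theorem \ref{tm:strict} it is heavy for large $t$. Keep halving its heavy subintervals until no piece is heavy. The final pieces partition $J_0$. Each is half of some $J\in\Jc$ inside $J_0$, and has mass less than $4A/(t|J|^2)$. Hence $t\mu(J_0)\le8A\,S/w(J_0)$, which proves the claim.

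Call $J\in\Jc$ \emph{bad} if $\mu(J^*)>D\mu(J)$. The interval $J^*$ is covered by six dyadic intervals of length $|J|$. If $J$ is bad, one of the six has mass above $8^3\mu(J)$. That one contains a dyadic $J'$ of length $|J|/8$ and mass above $8^2\mu(J)$. Then $J'$ is heavy and $w(J')\ge w(J)/2$, so $J'\in\Jc$. Each $J'$ arises from at most six intervals $J$, and
\[
w(J)\,|J|^{-2}\le\tfrac1{32}\,w(J')\,|J'|^{-2}.
\]
So the bad intervals contribute at most $\frac3{16}S$ to $S$. As $w\le K$, the family $\Jc'$ of the other intervals satisfies $\sum_{J\in\Jc'}|J|^{-2}\ge ct$.

The closure of each $J\in\Jc'$ satisfies \eqref{eq:good}. By Proposition \ref{pr:low}, $v\ge c|J|^{-2}$ on $J^\flat\subset I$. Almost every $\vr$ belongs to $J^\flat$ for at most one $J$ of each length. Summing a geometric series,
\[
\sum_{J\in\Jc'}|J|^{-3}\,\ind\{\vr\in J^\flat\}\le C\,v(\vr)^{3/2}\qquad\text{for almost every }\vr\in I.
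\]
Integration over $I$ completes the proof.
\end{proof}

\appendix

\section{A maximal inequality}

\begin{lm}\label{lm:max}
Let $(S_y)_{y\in\Zb}$ be random variables with $S_0=0$ and
\[
\Ev\,e^{\te(S_y-S_{y'})}\le e^{40K^2\te^2|y-y'|}\qquad\text{for all }y,y'\in\Zb,\ \te\in\Rb.
\]
There is $C=C(K)$ such that for all $u,\de>0$,
\[
\Bigl\|\max_{|y|\le u}|S_y|\Bigr\|_8\le C\sqrt u\qquad\text{and}\qquad\Bigl\|\sup_y\bigl\{|S_y|-\de|y|\bigr\}\Bigr\|_2\le\frac C\de.
\]
\end{lm}

\begin{proof}
The hypothesis gives $\|S_y-S_{y'}\|_8\le C|y-y'|^{1/2}$. An interval $[0,y]\subset[0,2^m]$ is a union of dyadic blocks, at most one of each length $2^i$. There are $2^{m-i}$ blocks of length $2^i$ in $[0,2^m]$. Therefore
\[
\Bigl\|\max_{0\le y\le2^m}|S_y|\Bigr\|_8\le\sum_{i=0}^m2^{(m-i)/8}\cdot C2^{i/2}\le C2^{m/2}.
\]
The same holds for negative $y$, and the first bound follows.

Now put $S_i^*=\max\{|S_y|:\ |y|\le2^i\de^{-2}\}$. Splitting the values of $y$ into dyadic shells, and using $(x-b)^+\le x^4/b^3$ for $x,b>0$,
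\[
0\le\sup_y\bigl\{|S_y|-\de|y|\bigr\}\le S_0^*+\sum_{i\ge0}\Bigl(S^*_{i+1}-\frac{2^i}\de\Bigr)^+\le S_0^*+\sum_{i\ge0}\frac{\de^3}{8^i}\,(S_{i+1}^*)^4.
\]
By the first bound, the $i$th term of the last sum has $L^2$ norm at most $C2^{-i}/\de$.
\end{proof}

\end{document}
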